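\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\fc}{\mathfrak c}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\diam}{diam}
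\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title{A quenched invariance principle for scale-free random environments of finite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gwynne, Miller and Sheffield proved a quenched invariance principle for planar random environments which are ergodic modulo scaling, under first moment bounds on the conductances and on the resistances. We prove that it holds in every dimension, with jumps of any length, as soon as the environment is connected and has finite specific Dirichlet energy. A bound on the resistances is used only to show that the limiting covariance matrix is non-degenerate. In particular, the quenched invariance principle holds for all stationary ergodic nearest-neighbor conductances on $\Z^d$ which are integrable and have integrable reciprocals.

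The main step is a weak-type maximal inequality, with a universal constant, which controls the displacement of a reversible Markov process at all time scales in terms of Dirichlet energy. This inequality also shows that the Kipnis--Varadhan functional central limit theorem holds from almost every starting point, which answers a question they raised in 1986.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Basic definitions}

This paper concerns the scaling limit of random walk in environments which need not have a typical length scale. We begin by adapting the definitions of Gwynne, Miller and Sheffield~\cite{gms} to an arbitrary dimension $d\geq1$. A reader interested mainly in $\Z^d$ or in general Markov chains may go directly to Sections~\ref{sec-overview} and~\ref{sec-variants}.

\begin{defn}
A \emph{cell configuration} in $\R^d$ consists of the following.
\begin{enumerate}
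\item A collection $\cH$ of compact sets of positive Lebesgue measure, called \emph{cells}, which cover $\R^d$. Distinct cells meet in a null set, and each bounded set meets finitely many cells.
\item A symmetric \emph{conductance} function $\fc:\cH\times\cH\to[0,\infty)$, vanishing on the diagonal, such that $\pi(H):=\sum_{H'}\fc(H,H')$ is finite for each cell $H$.
\end{enumerate}
We write $H\sim H'$ if $\fc(H,H')>0$, and we require the resulting graph to be connected.
\end{defn}

Cells need not be connected, adjacent cells need not touch, and a cell may have infinitely many neighbors. We encode $(\cH,\fc)$ by the atomic measure $\sum\fc(H,H')\delta_{(H,H')}$ on pairs of compact sets, so that configurations form a standard Borel space. We write $H_z$ for the cell containing $z$, which is unique for a.e.\ $z$, and we set
\[
\tau(H):=\frac{\Vol(H)}{\pi(H)},\qquad \phi_0(H):=\frac1{\Vol(H)}\int_Hz\,dz .
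\]

For $a>0$ and $z\in\R^d$, let $a(\cH-z)$ be the configuration whose cells are the sets $a(H-z)$ and whose conductances are \emph{multiplied by $a^{d-2}$}. This is the scaling proposed in~\cite[Section 1.5]{gms}. A measurable function of a configuration and of some marked cells or points has \emph{degree $p$} if applying such a map to all of its arguments multiplies it by $a^p$. Thus $\diam$, $\tau$, $\fc$ and $\Vol$ have degrees $1$, $2$, $d-2$ and $d$. We usually omit the argument $\cH$.

\begin{defn}
A random cell configuration is \emph{translation invariant modulo scaling} if each function $F(\cH,z,w)\geq0$ of degree $-d$ satisfies the mass transport identity
\begin{equation}\label{eqn-mtp}
\E\int_{\R^d}F(\cH,0,w)\,dw=\E\int_{\R^d}F(\cH,w,0)\,dw .
\end{equation}
It is \emph{ergodic modulo scaling} if, in addition, each event which is preserved by all of the maps $\cH\mapsto a(\cH-z)$ has probability $0$ or $1$.
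\end{defn}

For $d=2$, \eqref{eqn-mtp} is one of the equivalent conditions of~\cite[Definition 1.2]{gms}. It holds for every configuration which is stationary in the ordinary sense.

\subsection{Overview of results}\label{sec-overview}

Our main result, Theorem~\ref{thm-main}, says that ergodicity modulo scaling and finite specific Dirichlet energy imply quenched convergence to Brownian motion. It bears on three lines of earlier work.

\emph{Scale-free environments.} The invariance principle of~\cite[Theorems 1.5 and 1.16]{gms} is two-dimensional. Besides finite energy, it assumes a dual bound involving $1/\fc$, that adjacent cells intersect, and that the cells along any horizontal or vertical segment form a connected graph. Holden~\cite[Theorem 2.7]{holden} recently gave a planar variant with a weaker form of the last assumption. The extension to higher dimensions was posed as a problem in~\cite[Section 1.5]{gms}. It was raised again in~\cite[Problem 1.4]{bg} by Bou-Rabee and Gwynne, who treat sphere packings and Delaunay triangulations with particular geometric conductances.

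\emph{Random conductances on $\Z^d$.} For stationary ergodic conductances, finite energy gives the \emph{annealed} invariance principle~\cite{kv,dfgw}. In the nearest-neighbor case with $\E[\fc]+\E[1/\fc]<\infty$, the quenched statement is known for $d\leq2$; see Biskup~\cite{biskup}. In higher dimensions it was proved when $\E[\fc^p]+\E[\fc^{-q}]<\infty$ with $1/p+1/q<2/d$ by Andres, Deuschel and Slowik~\cite{ads}, and with $1/p+1/q<2/(d-1)$ by Bella and Sch\"affner~\cite{bs}. Biskup, Chen, Kumagai and Wang~\cite{bckw} allowed long jumps under the former condition. They also showed that the corrector can fail to be everywhere sublinear when $1/p+1/q>2/(d-1)$, and proposed controlling it along the path of the walk instead, as Ba and Mathieu~\cite{bm} had done for periodic diffusions. We obtain such control under the hypothesis of the annealed theorem.

\emph{Reversible Markov chains.} Kipnis and Varadhan asked in~\cite[Remark 1.7]{kv} whether their central limit theorem holds from almost every starting point. Derriennic and Lin~\cite{dl} and Cuny and Peligrad~\cite{cp} proved quenched central limit theorems under strengthened spectral conditions; see~\cite{peligrad} for a more recent account of the conjecture. Theorem~\ref{thm-kv} establishes it under the original condition.

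\subsection{Random walk on cells in $\R^d$}

We consider random cell configurations which satisfy two hypotheses.
\begin{enumerate}
\item \textbf{Ergodicity.} $\cH$ is ergodic modulo scaling.
\item \textbf{Finite energy.} We have
\begin{equation}\label{eqn-energy}
\E\left[\frac1{\Vol(H_0)}\sum_{H\in\cH}\fc(H_0,H)\diam(H_0\cup H)^2\right]<\infty .
\end{equation}
\end{enumerate}
Let $Y$ be the discrete-time walk with $Y_0=H_0$ and transition probabilities $\fc(H,H')/\pi(H)$. Put $t_n:=\sum_{0\le j<n}\tau(Y_j)$ and $X_t:=Y_n$ for $t\in[t_n,t_{n+1})$. Let $\widehat X_t$ be any point of the cell $X_t$.

\begin{thm}\label{thm-main}
Let $d\geq1$ and assume the two hypotheses above. Then a.s.\ $t_n\to\infty$. Moreover, there is a deterministic covariance matrix $\Sigma$ such that, for a.e.\ $\cH$, the conditional law of $(\ep\widehat X_{t/\ep^2})_{t\geq0}$ given $\cH$ converges as $\ep\to0$, in the local uniform topology, to the law of Brownian motion from $0$ with covariance $\Sigma$. The same holds if the holding times are exponential with means $\tau(Y_j)$.
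\end{thm}

The matrix $\Sigma$ can be degenerate, as it is on $\Z$ when $\E[1/\fc]=\infty$. The remaining hypotheses of~\cite{gms} have $d$-dimensional versions which rule this out. It is enough to check them on a subgraph.

\begin{thm}\label{thm-nondeg}
In the setting of Theorem~\ref{thm-main}, let $\approx$ be a symmetric relation on cells whose indicator has degree $0$, such that $H\approx H'$ implies $H\sim H'$. Suppose that a.s., for each segment parallel to a coordinate axis, the cells which meet the segment form a connected graph under $\approx$. Suppose also that
\begin{equation}\label{eqn-dual}
\mathfrak r:=\E\left[\frac{\diam(H_0)^{2d-2}}{\Vol(H_0)}\,\pi^*(H_0)\right]<\infty,\qquad\text{where}\quad\pi^*(H):=\sum_{H'\approx H}\frac1{\fc(H,H')}.
\end{equation}
Then $\mathbf v\cdot\Sigma\mathbf v\geq c_d/\mathfrak r$ for each unit vector $\mathbf v$, where $c_d>0$ depends only on $d$.
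\end{thm}

If adjacent cells intersect, then $\diam(H\cup H')^2\leq2\diam(H)^2+2\diam(H')^2$ for $H\sim H'$. By mass transport (see~\eqref{eqn-cell-mtp}), the bound~\eqref{eqn-energy} is then equivalent to $\E[\diam(H_0)^2\pi(H_0)/\Vol(H_0)]<\infty$. Hence for $d=2$ the two theorems together contain the invariance principle of~\cite[Theorems 1.5 and 1.16]{gms}.

\begin{remark}
The expectation in~\eqref{eqn-energy} cannot be replaced by a moment of any order $p<1$, even on $\Z^2$, by the examples of Barlow, Burdzy and Tim\'ar~\cite{bbt}. We also note that~\cite{gms} proves recurrence, everywhere sublinearity of the corrector, and convergence uniformly in the starting point. We do not claim these. The first two are false in our generality, as shown by $\Z^3$ and by the examples of~\cite{bckw}.
\end{remark}

\subsection{Variants of Theorem~\ref{thm-main}}\label{sec-variants}

\subsubsection{Random conductances on $\Z^d$}

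\begin{thm}\label{thm-lattice}
Let $\{\fc(x,y)\}_{x\neq y\in\Z^d}$ be symmetric, non-negative, stationary and ergodic. Assume that the edges of positive conductance a.s.\ connect $\Z^d$ and that $\E\sum_x\fc(0,x)|x|^2<\infty$. Then the variable speed walk and the discrete-time walk both satisfy the quenched invariance principle with a deterministic covariance matrix. This matrix is non-degenerate if $\E[1/\fc(0,x)]<\infty$ for $|x|=1$.
\end{thm}

\begin{example}[Long-range percolation]
Add to the nearest-neighbor lattice $\Z^d$ an edge between each other pair $x,y$, independently with probability $|x-y|^{-s}$. By Theorem~\ref{thm-lattice}, simple random walk on this graph has a non-degenerate Brownian limit in the quenched sense whenever $s>d+2$. For $d\geq2$ this was proved for $s>2d$, and conjectured for $s>d+2$, in~\cite{bckw}.
\end{example}

\subsubsection{Additive functionals of reversible chains}

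\begin{thm}\label{thm-kv}
Let $(Z_n)$ be a Markov chain on a standard Borel space whose kernel $P$ is reversible and ergodic with respect to a probability measure $\mu$. Let $f\in L^2(\mu)$ be real, with spectral measure $m_f$ relative to $P$, and assume that $\int(1-\lambda)^{-1}m_f(d\lambda)<\infty$. For $\mu$-a.e.\ $x$, if $Z_0=x$ then the processes
\[
t\mapsto n^{-1/2}\sum_{0\leq j<\lfloor nt\rfloor}f(Z_j)
\]
converge in law, in the local uniform topology, to Brownian motion with variance $\int\frac{1+\lambda}{1-\lambda}\,m_f(d\lambda)$.
\end{thm}

\subsection{Why the dimension plays no role}\label{sec-why}

The convergence statements above all come from an inequality which involves no geometry. Let $\mu$ be a finite measure on a standard Borel space $S$. Let $q(x,dy)$ be a kernel with $\sup_xq(x,S)<\infty$ such that the measure $\nu(dx,dy):=\frac12\mu(dx)q(x,dy)$ is symmetric. Write $(Z_t)_{t\geq0}$ for the Markov process with jump rates $q$ and $\bP_x$ for its law started from $x$. Define
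\[
\nabla u(x,y):=u(y)-u(x),\qquad\cE(u):=\int(\nabla u)^2\,d\nu .
\]

\begin{thm}\label{thm-max}
There is a universal constant $C$ such that for each measurable $u:S\to\R$, each $\alpha>0$ and each $\delta\in(0,1)$,
\begin{equation}\label{eqn-max}
\mu\left\{x:\ \sup_{T>0}\bP_x\Big[\sup_{t\leq T}|u(Z_t)-u(x)|>\alpha\sqrt T\Big]>\delta\right\}\leq\frac{C\,\cE(u)}{\alpha^2\delta^2}.
\end{equation}
\end{thm}

For one fixed $T$, such a bound follows from the classical decomposition into forward and backward martingales, and is enough for annealed theorems. What we need is the supremum over $T$. A corrector is a limit in energy of functions which are obviously negligible along the walk, and~\eqref{eqn-max} shows that \emph{quenched} negligibility survives such limits.

\subsection{Outline}

\noindent\textbf{Section~\ref{sec-max}} proves Theorem~\ref{thm-max}. At the scale $R_k=2^k$ we replace $u$ by a nearly harmonic function $u_k$ with $|u_k-u|\leq R_k$. It then remains to control, for all $k$ at once, the energy density $V_k$ of $u_k$ seen by the process up to time $R_k^2$. The maximal ergodic theorem does not apply directly, since $V_k$ changes with $k$. However, $V_{k+1}-V_k$ is a divergence up to a summable error, and averaging at larger scales should remove a divergence. To turn this into an $L^2$ estimate we replace $V_k$ by a bounded function $\psi_k$, the solution of a Schr\"odinger equation with potential $V_k$.
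\medskip

\noindent\textbf{Section~\ref{sec-corrector}} constructs the corrector by the usual orthogonal projection, and transfers Theorem~\ref{thm-max} to scale-free environments by making the scale part of the state space.
\medskip

\noindent\textbf{Section~\ref{sec-conv}} proves an ergodic theorem along the walk, without the recurrence used in~\cite{gms}, and deduces Theorems~\ref{thm-main}, \ref{thm-nondeg}, \ref{thm-lattice} and~\ref{thm-kv}.

\subsection*{Basic notation}

We write $A\preceq B$ if $A\leq CB$ for a universal constant $C$. In Sections~\ref{sec-corrector} and~\ref{sec-conv}, $\P$ and $\E$ refer to all of the randomness, and $\bP$ denotes conditional probability given $\cH$. Sums over $j<n$ start at $j=0$.

\section{A maximal inequality for reversible processes}\label{sec-max}

In this section we work in the setting of Section~\ref{sec-why}. Norms and inner products are with respect to $\mu$ unless stated otherwise. Put
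\[
Lf(x):=\int\nabla f(x,y)\,q(x,dy),\qquad\Gamma(f,g)(x):=\frac12\int\nabla f(x,y)\nabla g(x,y)\,q(x,dy),
\]
and let $\Gamma(f):=\Gamma(f,f)$ and $\ol f(x,y):=(f(x)+f(y))/2$. The operator $L$ is bounded and self-adjoint on $L^2(\mu)$, and $\cE(f,g):=\int\nabla f\nabla g\,d\nu=-\la Lf,g\ra$. For bounded functions we have the identities
\begin{equation}\label{eqn-leibniz}
\nabla(fg)=\ol f\,\nabla g+\ol g\,\nabla f,\qquad\ol{fg}=\ol f\,\ol g+\tfrac14\nabla f\nabla g,\qquad\la\Gamma(f,g),h\ra=\int\ol h\,\nabla f\nabla g\,d\nu .
\end{equation}
Until the final step of the proof, $u$ is a fixed \emph{bounded} measurable function. We set $R_k:=2^k$ for $k\geq0$.

\subsection{Regularization by an obstacle problem}

Let $u_k$ be the minimizer of
\[
J_k(f):=\cE(f)+R_k^{-2}\|f-u\|_2^2
\]
over the closed convex set $\{f\in L^2(\mu):|f-u|\leq R_k\}$. We take a version which satisfies the constraint everywhere. Without the constraint, this would be the resolvent approximation of~\cite{kv}. The constraint will let us handle large jumps as well as the supremum over $t$ in~\eqref{eqn-max}. Define the bounded functions
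\[
w_k:=u_k-u,\qquad v_k:=u_{k+1}-u_k,\qquad\rho_k:=Lu_k-R_k^{-2}w_k,\qquad V_k:=\Gamma(u_k).
\]
Note that $|v_k|\leq3R_k$ and $\cE(u_k)\leq J_k(u_k)\leq J_k(u)=\cE(u)$. We collect the errors at scale $k$ into a number $a_k\geq0$, defined by
\begin{equation}\label{eqn-a}
a_k^2:=\cE(v_k)+\frac{\|v_k\|_2^2+\|w_{k+1}\|_2^2}{R_k^2}+R_k\|\rho_{k+1}\|_1+R_k\int_{\{|\nabla u|>R_k\}}|\nabla u|\,d\nu .
\end{equation}

\begin{lem}\label{lem-a}
We have $\sum_{k\geq0}a_k^2\preceq\cE(u)$.
\end{lem}
\begin{proof}
For each $h\in L^2(\mu)$,
\begin{equation}\label{eqn-expand}
J_k(u_k+h)-J_k(u_k)=\cE(h)+R_k^{-2}\|h\|_2^2-2\la\rho_k,h\ra .
\end{equation}
If $|w_k+h|\leq R_k$, then $u_k+sh$ satisfies the constraint for all $s\in[0,1]$, so $\la\rho_k,h\ra\leq0$. The choice $h=R_k\sgn(\rho_k)-w_k$ gives $\la\rho_k,w_k\ra\geq R_k\|\rho_k\|_1$. Consequently,
\[
\la\rho_{k+1},v_k\ra=\la\rho_{k+1},w_{k+1}-w_k\ra\geq(R_{k+1}-R_k)\|\rho_{k+1}\|_1=R_k\|\rho_{k+1}\|_1 .
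\]
We have $J_k(u_k)-J_{k+1}(u_k)=\frac34R_k^{-2}\|w_k\|_2^2$. Adding~\eqref{eqn-expand}, with index $k+1$ and $h=-v_k$, we get
\[
J_k(u_k)-J_{k+1}(u_{k+1})\geq\tfrac34R_k^{-2}\|w_k\|_2^2+\cE(v_k)+\tfrac14R_k^{-2}\|v_k\|_2^2+2R_k\|\rho_{k+1}\|_1 .
\]
The left sides sum to at most $J_0(u_0)\leq\cE(u)$. This handles all but the last term of~\eqref{eqn-a}. For that term, use $\sum_kR_k\one_{\{R_k<|\nabla u|\}}\leq2|\nabla u|$.
\end{proof}

\subsection{A bounded substitute for the energy density}

Define
\begin{equation}\label{eqn-psi}
\psi_k(x):=\int_0^\infty e^{-s}\,\bE_x\left[\exp\left(-R_k^{-2}\int_0^{sR_k^2}V_k(Z_t)\,dt\right)\right]ds\in[0,1].
\end{equation}
Thus $\psi_k(x)$ is close to $1$ when the process from $x$ is unlikely to see much of the energy of $u_k$ by time $R_k^2$. By the Feynman--Kac formula,
\begin{equation}\label{eqn-schrodinger}
(1+V_k-R_k^2L)\psi_k=1 .
\end{equation}
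Equivalently, $\psi_k$ is the minimizer in $L^2(\mu)$ of
\[
I_k(f):=\|1-f\|_2^2+\la V_k,f^2\ra+R_k^2\,\cE(f),
\]
a functional of the same form as that of Ambrosio and Tortorelli~\cite{at}. By~\eqref{eqn-schrodinger},
\begin{equation}\label{eqn-I}
\|1-\psi_k\|_1=I_k(\psi_k)\leq I_k(1)=\cE(u_k)\leq\cE(u).
\end{equation}
We set $b_k:=R_k\,\cE(\psi_k)^{1/2}$.

Although we control $V_k$ only in $L^1$, the product $V_k\psi_k^2$ acts like a bounded function when tested against functions of small energy. The proof is the standard ground state substitution (see, e.g.,~\cite{fs}).

\begin{lem}\label{lem-hardy}
For bounded $h$, we have $\la V_k\psi_k^2,h^2\ra\leq\|h\|_2^2+R_k^2\,\cE(h)$.
\end{lem}
\begin{proof}
Write $\psi=\psi_k$. Testing~\eqref{eqn-schrodinger} against $\psi h^2$ gives
\[
\la V_k\psi^2,h^2\ra=\la\psi(1-\psi),h^2\ra-R_k^2\,\cE(\psi,\psi h^2).
\]
At each pair $(x,y)$ we have $\nabla\psi\,\nabla(\psi h^2)=(\nabla(\psi h))^2-\psi(x)\psi(y)(\nabla h)^2\geq-(\nabla h)^2$.
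\end{proof}

The next lemma is the central estimate. It makes precise the idea that $V_{k+1}-V_k$ is nearly a divergence.

\begin{lem}\label{lem-key}
For $k\geq0$, $i,j\in\{k,k+1\}$ and bounded $\varphi$,
\[
|\la V_{k+1}-V_k,\psi_i\psi_j\varphi\ra|\preceq a_k(a_k+b_i+b_j)\|\varphi\|_\infty+a_kR_k\,\cE(\varphi)^{1/2}.
\]
\end{lem}
\begin{proof}
Abbreviate $R=R_k$, $v=v_k$ and $g=\psi_i\psi_j\varphi$. Since $V_{k+1}-V_k=2\Gamma(u_{k+1},v)-\Gamma(v)$, the identities~\eqref{eqn-leibniz} give
\begin{equation}\label{eqn-parts}
\la V_{k+1}-V_k,g\ra=-\la\Gamma(v),g\ra-2\la Lu_{k+1},gv\ra-2\int\ol v\,\nabla g\,\nabla u_{k+1}\,d\nu .
\end{equation}
The first term is at most $a_k^2\|\varphi\|_\infty$ in absolute value. For the second, the definition of $\rho_{k+1}$ gives
\[
|\la Lu_{k+1},gv\ra|\leq\big(R^{-2}\|w_{k+1}\|_2\|v\|_2+3R\|\rho_{k+1}\|_1\big)\|\varphi\|_\infty\preceq a_k^2\|\varphi\|_\infty .
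\]

We split the last integral in~\eqref{eqn-parts} according to the set $A:=\{|\nabla u|\leq R\}\subset S^2$. The constraint in the obstacle problem implies that $|\nabla u_l|\leq|\nabla u|+4R$ for $l\in\{k,k+1\}$. Off $A$, the integrand is therefore at most $3R\cdot2\|\varphi\|_\infty\cdot5|\nabla u|$ in absolute value. By~\eqref{eqn-a}, this part of the integral contributes $\preceq a_k^2\|\varphi\|_\infty$.

On $A$ we have $|\nabla u_l|\leq5R$ for $l\in\{k,k+1\}$. Using $|\nabla u_{k+1}-\nabla u_l|\leq|\nabla v|$, and then the second identity in~\eqref{eqn-leibniz} with $|\nabla\psi_l|\leq1$, we find that on $A$,
\[
|\ol v\,\ol{\psi_l}\,\nabla u_{k+1}|\leq|\ol v\,\ol{\psi_l}\,\nabla u_l|+3R|\nabla v|\leq|\ol{(v\psi_l)}\,\nabla u_l|+5R|\nabla v| .
\]
By convexity of the square, \eqref{eqn-leibniz} and Lemma~\ref{lem-hardy},
\[
\int\big(\ol{(v\psi_l)}\,\nabla u_l\big)^2d\nu\leq\la V_l\psi_l^2,v^2\ra\leq\|v\|_2^2+4R^2\cE(v)\preceq R^2a_k^2 .
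\]
Hence
\begin{equation}\label{eqn-flux}
\big\|\one_A\,\ol v\,\ol{\psi_l}\,\nabla u_{k+1}\big\|_{L^2(\nu)}\preceq Ra_k,\qquad l\in\{k,k+1\}.
\end{equation}
Finally, the product rule and $0\leq\psi_j\leq1$ give
\[
|\nabla g|\leq\|\varphi\|_\infty\big(\ol{\psi_i}\,|\nabla\psi_j|+\ol{\psi_j}\,|\nabla\psi_i|\big)+\ol{\psi_i}\,|\nabla\varphi| .
\]
By~\eqref{eqn-flux} and the Cauchy--Schwarz inequality, the integral over $A$ contributes $\preceq a_k(b_i+b_j)\|\varphi\|_\infty+a_kR\,\cE(\varphi)^{1/2}$.
\end{proof}

\subsection{Summing over scales}

We now show that, outside a set of small measure, all of the functions $\psi_k$ are close to $1$. We first bound their energies, then decompose their increments, and then apply the maximal ergodic theorem to a single function.

\begin{lem}\label{lem-b}
We have $\sum_{k\geq0}b_k^2\preceq\cE(u)$.
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem-key} with $i=j=k+1$ and $\varphi=1$. Since $\psi_k$ minimizes $I_k$, there is a universal $C$ such that
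\[
I_{k+1}(\psi_{k+1})=I_k(\psi_{k+1})+\tfrac34b_{k+1}^2+\la V_{k+1}-V_k,\psi_{k+1}^2\ra\geq I_k(\psi_k)+\tfrac12b_{k+1}^2-Ca_k^2 .
\]
Now sum over $k$ and use~\eqref{eqn-I}, Lemma~\ref{lem-a} and $b_0^2\leq I_0(\psi_0)$.
\end{proof}

\begin{lem}\label{lem-decomp}
There are numbers $s_k\geq0$ with $\sum_ks_k^2\preceq\cE(u)$ and functions $g_k,h_k\in L^2(\mu)$ such that
\begin{equation}\label{eqn-decomp}
\psi_k-\psi_{k+1}=g_k+R_k(-L)^{1/2}h_k,\qquad\|g_k\|_1\leq s_k^2,\qquad\|h_k\|_2\leq s_k .
\end{equation}
\end{lem}
\begin{proof}
Multiply the equation~\eqref{eqn-schrodinger} for $\psi_{k+1}$ by $\psi_k$, multiply the equation for $\psi_k$ by $\psi_{k+1}$, and subtract:
\[
\psi_k-\psi_{k+1}=(V_{k+1}-V_k)\psi_k\psi_{k+1}+R_k^2\psi_{k+1}L\psi_k-4R_k^2\psi_kL\psi_{k+1}.
\]
We test this against a bounded $\varphi$. The first term on the right is covered by Lemma~\ref{lem-key}. For the other two, if $\{i,j\}=\{k,k+1\}$ then
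\[
R_k^2|\la\psi_jL\psi_i,\varphi\ra|=R_k^2|\cE(\psi_i,\psi_j\varphi)|\leq b_ib_j\|\varphi\|_\infty+b_iR_k\,\cE(\varphi)^{1/2}.
\]
Let $s_k$ be a large universal multiple of $a_k+b_k+b_{k+1}$. Then $\sum_ks_k^2\preceq\cE(u)$ by Lemmas~\ref{lem-a} and~\ref{lem-b}, and
\begin{equation}\label{eqn-dual-bound}
\la\psi_k-\psi_{k+1},\varphi\ra\leq s_k^2\|\varphi\|_\infty+s_kR_k\|(-L)^{1/2}\varphi\|_2 .
\end{equation}

If $s_k=0$ we take $g_k=h_k=0$. Otherwise, consider the set of functions $g+R_k(-L)^{1/2}h$ with $g,h\in L^2(\mu)$, $\|g\|_1\leq s_k^2$ and $\|h\|_2\leq s_k$. It is the sum of a closed convex subset and a weakly compact convex subset of $L^2(\mu)$, so it is closed and convex. Its support function is the right side of~\eqref{eqn-dual-bound}, which is $+\infty$ when $\varphi\notin L^\infty$. By the Hahn--Banach theorem, the set contains $\psi_k-\psi_{k+1}$.
\end{proof}

\begin{prop}\label{prop-psi}
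For $\delta\in(0,1)$, we have $\mu\{\sup_k(1-\psi_k)>\delta\}\preceq\delta^{-2}\cE(u)$.
\end{prop}
\begin{proof}
We compare $1-\psi_k$ with an ergodic average up to a square summable error, in the manner of Stein~\cite{stein}. Let $G_k:=(1-R_k^2L)^{-1}$, which preserves positivity. Put $g:=1-\psi_0+\sum_j|g_j|$, so that $\|g\|_1\preceq\cE(u)$ by~\eqref{eqn-I} and Lemma~\ref{lem-decomp}. Summing~\eqref{eqn-decomp} over the indices below $k$ and applying $G_k$ gives
\[
1-\psi_k\leq G_kg+r_k,\qquad\text{where}\quad r_k:=(1-G_k)(1-\psi_k)+\sum_{j<k}R_j(-L)^{1/2}G_kh_j .
\]
For $t\geq0$ we have $t^2/(1+t^2)\leq t$ and $t/(1+t^2)\leq1$. The spectral theorem for $R_k(-L)^{1/2}$ therefore yields
\[
\|r_k\|_2\leq b_k+\sum_{j<k}2^{j-k}s_j .
\]
Hence $\sum_k\|r_k\|_2^2\preceq\cE(u)$, and so $\mu\{\sup_k|r_k|>\delta/2\}\preceq\delta^{-2}\cE(u)$.

Next let $A_tg:=t^{-1}\int_0^te^{sL}g\,ds$. Then $G_kg=\int_0^\infty se^{-s}A_{sR_k^2}g\,ds\leq\sup_tA_tg$. The Hopf--Dunford--Schwartz maximal inequality~\cite[Section VIII.7]{ds} applies to semigroups which contract both $L^1$ and $L^\infty$, and gives $\mu\{\sup_tA_tg>\delta/2\}\preceq\delta^{-1}\|g\|_1$. Adding the two bounds completes the proof.
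\end{proof}

\subsection{Proof of Theorem~\ref{thm-max}}

\begin{lem}\label{lem-one-scale}
Let $p_k(x):=R_k^{-1}\bE_x\int_0^{R_k^2}|\rho_k(Z_t)|\,dt$. For each $x$ and $k$,
\[
\bP_x\Big[\sup_{t\leq R_k^2}|u(Z_t)-u(x)|>5R_k\Big]\preceq1-\psi_k(x)+p_k(x).
\]
\end{lem}
\begin{proof}
Write $R=R_k$. The process $M_t:=u_k(Z_t)-u_k(x)-\int_0^tLu_k(Z_s)\,ds$ is a martingale with the continuous predictable bracket $\la M\ra_t=2\int_0^tV_k(Z_s)\,ds$, and
\[
u(Z_t)-u(x)=M_t+\int_0^t\rho_k(Z_s)\,ds+\left(R^{-2}\int_0^tw_k(Z_s)\,ds+w_k(x)-w_k(Z_t)\right).
\]
For $t\leq R^2$, the expression in parentheses is at most $3R$ in absolute value. The probability that $\int_0^{R^2}|\rho_k(Z_s)|\,ds>R$ is at most $p_k(x)$. To treat $M$, put $Q:=R^{-2}\la M\ra_{R^2}$. Stopping when the bracket reaches $R^2$ and applying Doob's inequality, we get
\[
\bP_x\Big[\sup_{t\leq R^2}|M_t|>R\Big]\leq\bP_x[Q\geq1]+\bE_x[Q\wedge1]\preceq\bE_x[1-e^{-Q/2}].
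\]
The part $s\geq1$ of the integral~\eqref{eqn-psi} shows that $\bE_x[1-e^{-Q/2}]\leq e\,(1-\psi_k(x))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-max}]
Suppose first that $u$ is bounded. Each $T>1$ lies in $(R_{k-1}^2,R_k^2]$ for some $k\geq1$, and then $5R_k<10\sqrt T$. By Lemma~\ref{lem-one-scale},
\[
\sup_{T>1}\bP_x\Big[\sup_{t\leq T}|u(Z_t)-u(x)|>10\sqrt T\Big]\preceq\sup_k(1-\psi_k(x))+\sum_{k\geq1}p_k(x).
\]
Since $\mu$ is invariant, $\|p_k\|_1=R_k\|\rho_k\|_1\leq2a_{k-1}^2$. Proposition~\ref{prop-psi}, Lemma~\ref{lem-a} and Markov's inequality now give~\eqref{eqn-max} with $\alpha=10$ and with the supremum restricted to $T>1$.

For $\ep>0$, replacing $(q,u)$ by $(\ep q,\ep^{-1/2}u)$ leaves the energy unchanged and turns this restriction into $T>\ep$. We may thus remove it by sending $\ep\to0$. Replacing $u$ by $10u/\alpha$ gives general $\alpha$. Finally, if $u$ is unbounded we apply the result to $u^N:=(u\wedge N)\vee(-N)$ and use that $|\nabla u^N|$ increases to $|\nabla u|$ as $N\to\infty$.
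\end{proof}

\section{Existence and control of the corrector}\label{sec-corrector}

From now on $\cH$ satisfies the hypotheses of Theorem~\ref{thm-main}. We first record some consequences of~\eqref{eqn-mtp}. If each point which lies in several cells spreads unit mass over these cells, then no mass is received anywhere. So $H_0$ is a.s.\ unique, and we may set all transports to zero at such points. Next, if $f(H,H')\geq0$ has degree $d$, then~\eqref{eqn-mtp} for $F(z,w)=f(H_z,H_w)/(\Vol(H_z)\Vol(H_w))$ reads
\begin{equation}\label{eqn-cell-mtp}
\E\left[\frac1{\Vol(H_0)}\sum_Hf(H_0,H)\right]=\E\left[\frac1{\Vol(H_0)}\sum_Hf(H,H_0)\right].
\end{equation}
In particular, a property of $(\cH,H)$ which is invariant under translation and scaling, and which holds a.s.\ for $H=H_0$, holds a.s.\ for all cells. To see this, let $f(H,H')$ be $\Vol(H')$ if the property fails at $H'$ and $0$ otherwise.

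\subsection{Existence of the corrector}

Consider the Hilbert space of antisymmetric functions $\eta(H,H')$ of degree $1$, defined for $H\sim H'$, with finite norm
\[
\|\eta\|^2:=\E\left[\frac1{\Vol(H_0)}\sum_H\fc(H_0,H)\,\eta(H_0,H)^2\right].
\]
Let $\cT$ be the space of real functions $f(H)$ of degree $1$ such that $|f(H)|/\diam(H)$ is bounded by a deterministic constant. By~\eqref{eqn-energy}, the Hilbert space contains $\nabla f(H,H'):=f(H')-f(H)$ for each $f\in\cT$, and also each coordinate of $\nabla\phi_0$. Let $\cG$ be the closure of $\{\nabla f:f\in\cT\}$.

Suppose that $f_i\in\cT$ and $\nabla f_i\to\eta$ in norm. Along a subsequence, the convergence holds a.s.\ on all edges at $H_0$, hence on all edges. So $\eta$ sums to zero around cycles. Since the graph is connected, $\eta=\nabla\chi$ for a unique $\chi:\cH\to\R$ with $\chi(H_0)=0$, and along the subsequence
\begin{equation}\label{eqn-pointwise}
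f_i(H)-f_i(H_0)\to\chi(H)\quad\text{for all }H\in\cH,\text{ a.s.}
\end{equation}

We define the \emph{corrector} $\chi_\infty:\cH\to\R^d$ by requiring that $\chi_\infty(H_0)=0$ and that each coordinate of $-\nabla\chi_\infty$ be the orthogonal projection onto $\cG$ of the corresponding coordinate of $\nabla\phi_0$. Put $\phi_\infty:=\phi_0+\chi_\infty$ and
\begin{equation}\label{eqn-Sigma}
D(H):=\frac1{\Vol(H)}\sum_{H'}\fc(H,H')\,\nabla\phi_\infty(H,H')\,\nabla\phi_\infty(H,H')^{\mathsf T},\qquad\Sigma:=\E[D(H_0)].
\end{equation}
The matrix $D(H)$ has degree $0$, and $D(H_0)$ is integrable. By construction,
\begin{equation}\label{eqn-variational}
\mathbf v\cdot\Sigma\mathbf v=\inf_{f\in\cT}\|\nabla(\mathbf v\cdot\phi_0+f)\|^2,\qquad\mathbf v\in\R^d .
\end{equation}

\begin{lem}\label{lem-harmonic}
Almost surely, $\sum_{H'}\fc(H,H')\nabla\phi_\infty(H,H')=0$ for each cell $H$.
\end{lem}
\begin{proof}
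Let $\eta$ be a coordinate of $\nabla\phi_\infty$ and let $\beta(H):=\sum_{H'}\fc(H,H')\eta(H,H')$. The sum a.s.\ converges absolutely by the Cauchy--Schwarz inequality. For $f\in\cT$, orthogonality, antisymmetry and~\eqref{eqn-cell-mtp} give
\[
0=\la\eta,\nabla f\ra=-2\,\E\big[f(H_0)\beta(H_0)/\Vol(H_0)\big].
\]
All of the terms here are absolutely integrable, by~\eqref{eqn-energy} and the Cauchy--Schwarz inequality. Taking $f(H)=\diam(H)\sgn\beta(H)$ shows that $\beta$ a.s.\ vanishes at $H_0$, hence at every cell.
\end{proof}

\subsection{The maximal inequality modulo scaling}

Let $\xi_0,\xi_1,\dots$ be independent mean-one exponential variables, independent of $(\cH,Y)$. The jump times of the walk with exponential holding times are $\sigma_n:=\sum_{j<n}\tau(Y_j)\xi_j$. We do not yet know that $\sigma_n\to\infty$. For $\chi:\cH\to\R$ and $\alpha>0$, define
\begin{equation}\label{eqn-Phi}
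\Phi_\alpha(\chi):=\sup_{T>0}\bP\Big[\text{there is an $n$ with }\sigma_n\leq T\text{ and }|\chi(Y_n)-\chi(Y_0)|>\alpha\sqrt T\Big].
\end{equation}

\begin{prop}\label{prop-transfer}
If $\nabla\chi\in\cG$, $\alpha>0$ and $\delta\in(0,1)$, then $\P[\Phi_\alpha(\chi)>\delta]\preceq\alpha^{-2}\delta^{-2}\|\nabla\chi\|^2$.
\end{prop}

The environment seen from the walk need not be stationary, so Theorem~\ref{thm-max} does not apply to it directly. We restore reversibility by giving the logarithm of the scale Lebesgue measure, as in Maharam's skew product~\cite{maharam}, and then restrict to a long interval of scales.

\begin{proof}[Proof of Proposition~\ref{prop-transfer}]
If~\eqref{eqn-pointwise} holds, then $\Phi_\alpha(\chi)\leq\liminf_i\Phi_\alpha(f_i)$ by Fatou's lemma. By a second application of Fatou's lemma, it suffices to prove the bound for $f\in\cT$ in place of $\chi$.
\medskip

\noindent\emph{Step 1: a reversible process.} Let $\Omega$ be the space of configurations with a marked cell $H$ satisfying $\phi_0(H)=0$ and $\tau(H)=1$. Each pair $(\cH,H)$ has a unique translated and scaled copy $\omega(H)\in\Omega$. For $r\in\R$, set
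\[
\ell(H):=\tfrac12\log\tau(H),\qquad x_r(H):=(\omega(H),\,r+\ell(H))\in\Omega\times\R .
\]
The point $x_r(H)$ encodes $e^r\cH$ as seen from $e^rH$. Let $q$ be the kernel on $\Omega\times\R$ which jumps from $x_r(H)$ to $x_r(H')$ at rate $e^{-2r}\fc(H,H')/\Vol(H)$ for each $H'$, and let $u(x_r(H)):=e^rf(H)$. These are well defined, since replacing $(\cH,r)$ by $(a(\cH-z),r-\log a)$ changes none of the expressions. The total jump rate from $(\omega,s)$ is $e^{-2s}$.

Let $\mu$ be the product of the law of $\omega(H_0)$ and Lebesgue measure. For measurable $K\geq0$,
\begin{equation}\label{eqn-edge-measure}
\iint K(x,y)\,\mu(dx)q(x,dy)=\E\left[\frac1{\Vol(H_0)}\sum_H\fc(H_0,H)\int_\R e^{-2r}K(x_r(H_0),x_r(H))\,dr\right].
\end{equation}
The inner integral has degree $2$, so its product with $\fc$ has degree $d$. By~\eqref{eqn-cell-mtp}, the measure $\mu(dx)q(x,dy)$ is symmetric.

Now restrict $\mu$ to $S_N:=\Omega\times[-N,N]$ and suppress all jumps which leave $S_N$. The restricted measure is finite, the jump rates are bounded, and symmetry is preserved. So Theorem~\ref{thm-max} applies on $S_N$. By~\eqref{eqn-edge-measure}, the energy of $u$ on $S_N$ is at most $N\|\nabla f\|^2$.
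\medskip

\noindent\emph{Step 2: comparison with the walk.} Fix $m\geq1$ and $0<b<N$. Define $\Phi_\alpha^m(f)$ as in~\eqref{eqn-Phi}, but allowing only $n\leq m$. Let $B$ be the event that
\[
\Phi^m_\alpha(f)>\delta\qquad\text{and}\qquad\bP\Big[\max_{n\leq m}|\ell(Y_n)-\ell(Y_0)|>b\Big]\leq\delta/2 .
\]
This event depends only on $\omega(H_0)$. Suppose that it occurs and that $|r+\ell(H_0)|\leq N-b$. The process on $S_N$ started from $x_r(H_0)$ can then be coupled with the walk so that, except with probability at most $\delta/2$, it is at $x_r(Y_n)$ at time $e^{2r}\sigma_n$ for each $n\leq m$. In this coupling times are multiplied by $e^{2r}$ and increments of $f$ by $e^r$. Hence $x_r(H_0)$ belongs to the set in~\eqref{eqn-max}, with $\delta/2$ in place of $\delta$. It follows that
\[
2(N-b)\,\P[B]\preceq\alpha^{-2}\delta^{-2}N\|\nabla f\|^2 .
\]
We conclude by sending $N\to\infty$, then $b\to\infty$, and then $m\to\infty$.
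\end{proof}

\section{Convergence of random walk to Brownian motion}\label{sec-conv}

We will apply the martingale central limit theorem to $\phi_\infty(Y_n)$ and use Proposition~\ref{prop-transfer} to discard the corrector. Both steps need an ergodic theorem along the walk, which we prove first.

\subsection{Ergodic averages along the walk}

Extend $Y$ to negative times by a second walk from $H_0$, conditionally independent of the first given $\cH$. View $(\cH,(Y_n)_{n\in\Z})$ modulo translation and scaling, and let $\theta$ be the invertible map which shifts the index of $Y$ by one. For a function $F(\cH,Y)$ of degree $0$, set
\[
UF:=\frac{\tau(Y_1)}{\tau(Y_0)}\,F\circ\theta,\qquad\mathcal A_nF:=\frac{\sum_{j<n}U^jF}{\sum_{j<n}U^j1}=\frac1{t_n}\sum_{j<n}\tau(Y_j)\,F\circ\theta^j .
\]

\begin{lem}\label{lem-U}
If $F\geq0$, then $\E[UF]=\E[F]$.
\end{lem}
\begin{proof}
For $H\sim H'$, let $g(H,H')$ be the mean of $F$ when $Y_{-1}=H$, $Y_0=H'$, and the path is continued in both directions by independent walks on $\cH$. The function $\fc(H,H')\tau(H')g(H,H')$ has degree $d$. Since $\pi\tau=\Vol$, the identity~\eqref{eqn-cell-mtp} gives
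\[
\E[UF]=\E\left[\sum_H\frac{\fc(H_0,H)\tau(H)}{\Vol(H_0)}\,g(H_0,H)\right]=\E\left[\sum_H\frac{\fc(H,H_0)}{\pi(H_0)}\,g(H,H_0)\right]=\E[F].\qedhere
\]
\end{proof}

Thus $\theta$ is non-singular and $U$ is a positive isometry of $L^1(\P)$. We will use two classical facts; see~\cite[Chapter 3]{krengel} and~\cite[Chapters 1 and 2]{aaronson}.
\begin{enumerate}
\item[(a)] (Chacon--Ornstein.) For integrable $F$, the ratios $\mathcal A_nF$ converge a.s.\ to a finite limit.
\item[(b)] (Hopf, Hurewicz.) Suppose that $\sum_jU^j1=\infty$ a.s. Then $\theta$ is conservative, so that almost every point of any measurable set returns to that set infinitely often. Moreover, the limit in (a) is the conditional expectation of $F$ given the $\theta$-invariant $\sigma$-algebra.
\end{enumerate}
Note that $\diam(Y_0)^2/\tau(Y_0)$ has degree $0$ and is integrable by~\eqref{eqn-energy}. Note also that, by Lemma~\ref{lem-harmonic}, given $\cH$ and $Y_0,\dots,Y_j$ the increment
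\[
\Delta_j:=\phi_\infty(Y_{j+1})-\phi_\infty(Y_j)
\]
has mean zero and covariance matrix $\tau(Y_j)D(Y_j)$.

\begin{lem}\label{lem-explosion}
Almost surely, $t_n\to\infty$.
\end{lem}
\begin{proof}
We work on the event $\{\sup_nt_n<\infty\}$, on which a.s.\ also $\sup_n\sigma_n<\infty$. By (a), on this event a.s.
\[
\sum_{j\ge0}\tau(Y_j)\operatorname{tr}D(Y_j)<\infty\qquad\text{and}\qquad\sum_{j\ge0}\diam(Y_j)^2<\infty .
\]
The first bound says that the local martingale $\phi_\infty(Y_n)$ has a finite total bracket, so it is a.s.\ bounded.

Let $\chi$ be a coordinate of $\chi_\infty$. By Proposition~\ref{prop-transfer}, a.s.\ $\Phi_\alpha(\chi)$ decreases to $0$ as $\alpha\to\infty$. Hence a.s.\ $\sup\{|\chi(Y_n)|:\sigma_n\leq T\}<\infty$ for each integer $T$. On our event, $\chi_\infty(Y_n)$ is therefore bounded, and so is $\phi_0(Y_n)$. The diameters are bounded too, so the walk visits only finitely many cells. But then $\inf_j\tau(Y_j)>0$, which is incompatible with $\sup_nt_n<\infty$.
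\end{proof}

\begin{lem}\label{lem-ergodic}
If $F$ is an integrable function of $(\cH,(Y_n)_{n\geq0})$ of degree $0$, then a.s.\ $\mathcal A_nF\to\E[F]$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem-explosion} and (b), the limit exists and has mean $\E[F]$. We must show that for each $a\in\R$ the event $B:=\{t_n\to\infty,\ \limsup_n\mathcal A_nF>a\}$ is trivial. This event is shift invariant and depends only on $\cH$ and the forward path. Let $h(H)$ be its conditional probability given $\cH$ for the walk started from $H$, which is a function of degree $0$.

By the Markov property and L\'evy's zero-one law, $h(Y_n)\to\one_B$ a.s. By conservativity, $h(Y_0)$ is a.s.\ a limit point of the sequence $h(Y_n)$. Thus $h(Y_0)=\one_B$ a.s., and by non-singularity also $h(Y_1)=\one_B$ a.s. So $h$ a.s.\ takes the same value at $H_0$ as at all of its neighbors. The same is then true at every cell, and by connectedness $h\equiv\one_B$ on $\cH$. Hence $B$ agrees a.s.\ with the event $\{h\equiv1\}$, which is trivial by ergodicity modulo scaling.
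\end{proof}

Let $n(T):=\max\{n:t_n\leq T\}$, so that $X_T=Y_{n(T)}$. Given $\cH$, this is a stopping time for $Y$, because $t_{n+1}$ is determined by $Y_0,\dots,Y_n$.

\begin{lem}\label{lem-small}
Almost surely, as $T\to\infty$,
\begin{equation}\label{eqn-small}
\max_{0\le j\leq n(T)}\big(\tau(Y_j)+\diam(Y_j)^2\big)=o(T)\qquad\text{and}\qquad t_{n(T)}/T\to1 .
\end{equation}
Moreover, for a.e.\ $\cH$,
\begin{equation}\label{eqn-clocks}
T^{-1}\max_{n\leq n(T)+1}|\sigma_n-t_n|\to0\quad\text{in $\bP$-probability}.
\end{equation}
\end{lem}
\begin{proof}
Let $F:=1+\diam(Y_0)^2/\tau(Y_0)$. By Lemmas~\ref{lem-U} and~\ref{lem-ergodic}, a.s.
\[
\frac{\tau(Y_n)\,F\circ\theta^n-\tau(Y_0)F}{t_n}=\mathcal A_n(UF)-\mathcal A_nF\to0 .
\]
So $\tau(Y_n)+\diam(Y_n)^2=o(t_n)$, which implies~\eqref{eqn-small}. Given $(\cH,Y)$, the process $\sigma_n-t_n$ has independent centered increments. Its variance at time $n(T)+1$ is $\sum_{j=0}^{n(T)}\tau(Y_j)^2=o(T^2)$. Kolmogorov's inequality now gives~\eqref{eqn-clocks}.
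\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}

We can now show that the corrector is sublinear along the path of the walk.

\begin{prop}\label{prop-sublinear}
For a.e.\ $\cH$, we have $T^{-1/2}\sup_{t\leq T}|\chi_\infty(X_t)|\to0$ in $\bP$-probability as $T\to\infty$.
\end{prop}
\begin{proof}
Let $\chi$ be a coordinate of $\chi_\infty$, fix $\alpha>0$, and set
\[
\Lambda:=\limsup_{T\to\infty}\bP\Big[\sup_{t\leq T}|\chi(X_t)|>2\alpha\sqrt T\Big].
\]
If $f\in\cT$, then a.s.\ $\sup_{t\leq T}|f(X_t)|=o(\sqrt T)$ by~\eqref{eqn-small}. By~\eqref{eqn-clocks}, a.s.\ $\bP[\sigma_{n(T)}\leq2T]\to1$. Since $2\alpha>\sqrt2\,\alpha$, it follows that a.s.\ $\Lambda\leq\Phi_\alpha(\chi-f)$. By Proposition~\ref{prop-transfer}, for each $\delta\in(0,1)$,
\[
\P[\Lambda>\delta]\preceq\alpha^{-2}\delta^{-2}\inf_{f\in\cT}\|\nabla\chi-\nabla f\|^2=0 .
\]
Thus a.s.\ $\Lambda=0$ for all rational $\alpha>0$.
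\end{proof}

We use the martingale central limit theorem in the following form~\cite[Theorem VIII.3.33]{js}.

\begin{thm}\label{thm-mclt}
Let $\Delta_j$ be $\mathcal F_{j+1}$-measurable random vectors which, given $\mathcal F_j$, have finite second moment and mean zero. Let $n(T)$ be a non-decreasing, right-continuous family of finite stopping times with $n(0)=0$. Suppose that, for a deterministic matrix $\Sigma$ and each $\delta>0$,
\[
\frac1T\sum_{j<n(T)}\bE\big[\Delta_j\Delta_j^{\mathsf T}\mid\mathcal F_j\big]\to\Sigma\qquad\text{and}\qquad\frac1T\sum_{j<n(T)}\bE\big[|\Delta_j|^2\one_{\{|\Delta_j|^2>\delta T\}}\mid\mathcal F_j\big]\to0
\]
in probability as $T\to\infty$. Then $t\mapsto\ep\sum_{j<n(t/\ep^2)}\Delta_j$ converges in law as $\ep\to0$ to Brownian motion with covariance $\Sigma$.
\end{thm}

This is often stated for square integrable increments. To reduce to that case on a time horizon $T$, discard all increments from the first index at which the sum of the conditional second moments exceeds $(1+\operatorname{tr}\Sigma)T$.

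\begin{proof}[Proof of Theorem~\ref{thm-main}]
The first assertion is Lemma~\ref{lem-explosion}. We check the conditions of Theorem~\ref{thm-mclt} under $\bP$ for the increments $\Delta_j$ of $\phi_\infty(Y)$, with $\Sigma$ as in~\eqref{eqn-Sigma}. By Lemma~\ref{lem-ergodic} and~\eqref{eqn-small}, a.s.\ $T^{-1}\sum_{j<n(T)}\tau(Y_j)D(Y_j)\to\Sigma$. This is the first condition.

For the second, let $K>0$ and consider the following function of degree $0$:
\[
e_K(H):=\frac1{\Vol(H)}\sum_{H'}\fc(H,H')\,|\nabla\phi_\infty(H,H')|^2\,\one_{\{|\nabla\phi_\infty(H,H')|^2>K\tau(H)\}} .
\]
By~\eqref{eqn-small}, a.s.\ for large $T$ we have $K\tau(Y_j)\leq\delta T$ for all $j<n(T)$. The second expression in Theorem~\ref{thm-mclt} is then at most $T^{-1}\sum_{j<n(T)}\tau(Y_j)e_K(Y_j)$. This converges a.s.\ to $\E[e_K(H_0)]$, which tends to $0$ as $K\to\infty$ by dominated convergence.

Hence for a.e.\ $\cH$, the process $\ep\phi_\infty(X_{t/\ep^2})$ converges under $\bP$ to Brownian motion with covariance $\Sigma$. Since
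\[
|\widehat X_t-\phi_\infty(X_t)|\leq\diam(X_t)+|\chi_\infty(X_t)|,
\]
the same holds for $\ep\widehat X_{t/\ep^2}$, by~\eqref{eqn-small} and Proposition~\ref{prop-sublinear}.

Finally, the walk with exponential holding times is $X_{\lambda(t)}$, where $\lambda$ is piecewise linear with $\lambda(\sigma_n)=t_n$. By~\eqref{eqn-clocks}, a.s.\ $\sigma_n\to\infty$, and $T^{-1}\sup_{t\leq T}|\lambda(t)-t|\to0$ in $\bP$-probability. So this walk has the same limit.
\end{proof}

\subsection{The covariance matrix is non-degenerate}

As in~\cite[Section 2.4]{gms}, we use the Cauchy--Schwarz inequality to bound the variation of a function along lines by its energy. We average over cubes whose size is a Lipschitz function of the center, so that mass transport can replace a spatial ergodic theorem.

\begin{proof}[Proof of Theorem~\ref{thm-nondeg}]
Fix a unit vector $\mathbf v$ and $f\in\cT$ with $|f|\leq K_0\diam$, and put $u:=\mathbf v\cdot\phi_0+f$. By~\eqref{eqn-variational}, we need to show that $\|\nabla u\|^2\geq c_d/\mathfrak r$. Let $\dist$ denote distance in the $\ell^\infty$ norm, and set
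\[
W(H):=\sum_{H'\approx H}|\nabla u(H,H')|,\qquad g(z):=\sum_H\frac{W(H)}{\diam(H)}\one_{\{\dist(z,H)\leq\diam(H)\}} .
\]
We have $W(H)^2\leq\pi^*(H)\sum_{H'}\fc(H,H')\nabla u(H,H')^2$. By~\eqref{eqn-mtp} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eqn-g-upper}
\E[g(0)]\leq3^d\,\E\left[\frac{W(H_0)\diam(H_0)^{d-1}}{\Vol(H_0)}\right]\leq3^d\,\mathfrak r^{1/2}\|\nabla u\| .
\end{equation}
It remains to bound $\E[g(0)]$ below by a constant depending only on $d$.

Let $K:=3\sqrt d\,(1+K_0)$ and define
\[
R(z):=\sup_{H\in\cH}\big(K\diam(H)-\tfrac12\dist(z,H)\big)>0,\qquad Q(z):=z+[-R(z),R(z)]^d .
\]
We claim that $R$ is a.s.\ finite. Each cell has a neighbor under $\approx$, so $\pi\pi^*\geq1$. Hence~\eqref{eqn-energy}, \eqref{eqn-dual} and the Cauchy--Schwarz inequality give $\E[\diam(H_0)^d/\Vol(H_0)]<\infty$. By~\eqref{eqn-mtp}, the expected number of cells with $\dist(0,H)\leq2K\diam(H)$ is at most $(4K+1)^d$ times this expectation. So $R(0)<\infty$ a.s., and therefore $R$ is finite and $\frac12$-Lipschitz in the $\ell^\infty$ norm. In particular,
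\begin{equation}\label{eqn-R}
\tfrac12R(z)\leq R(y)\leq\tfrac32R(z),\qquad y\in Q(z).
\end{equation}

If a cell $H$ contains a point $y\in Q(z)$, then $K\diam(H)\leq R(y)\leq\frac32R(z)$, and so
\begin{equation}\label{eqn-u-linear}
|u(H)-\mathbf v\cdot y|\leq(1+K_0)\diam(H)\leq\frac{R(z)}{2\sqrt d}.
\end{equation}
Choose $i$ with $|\mathbf v_i|\geq d^{-1/2}$, and let $P$ be a segment crossing $Q(z)$ in the $i$th coordinate direction. By~\eqref{eqn-u-linear}, the values of $u$ at cells containing the two endpoints of $P$ differ by at least $R(z)/\sqrt d$. These cells are joined by a simple $\approx$-path of cells which meet $P$. Moreover, each cell $H$ which meets $P$ has diameter less than the length of $P$, so a subsegment of $P$ of length $\diam(H)$ lies within distance $\diam(H)$ of $H$. Therefore
\[
\int_Pg\geq\sum_{H\cap P\neq\emptyset}W(H)\geq\frac{R(z)}{\sqrt d},\qquad\text{and so}\qquad R(z)^{-d}\int_{Q(z)}g(y)\,dy\geq\frac{2^{d-1}}{\sqrt d}.
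\]

Now apply~\eqref{eqn-mtp} to $F(z,y):=R(z)^{-d}g(y)\one_{\{y\in Q(z)\}}$. If $0\in Q(z)$, then~\eqref{eqn-R} gives $R(z)\geq\frac23R(0)$ and $|z|_\infty\leq2R(0)$. Hence $\int F(z,0)\,dz\leq6^dg(0)$, and we obtain $6^d\,\E[g(0)]\geq2^{d-1}/\sqrt d$. Together with~\eqref{eqn-g-upper}, this proves the theorem.
\end{proof}

\subsection{Proof of Theorems~\ref{thm-lattice} and~\ref{thm-kv}}

\begin{proof}[Proof of Theorem~\ref{thm-lattice}]
Let $w$ be uniform on $[0,1]^d$ and independent of $\fc$, and assign to $x\in\Z^d$ the cell $x-w+[0,1]^d$. The resulting configuration is stationary and ergodic under translations of $\R^d$, hence ergodic modulo scaling, and it satisfies~\eqref{eqn-energy}. Its walk with exponential holding times is the variable speed walk, so Theorem~\ref{thm-main} gives the claim for that walk.

For the discrete-time walk, apply Lemma~\ref{lem-ergodic} to $F=\pi(Y_0)\Vol(Y_0)^{(2-d)/d}$, which has degree $0$. Our cells have unit volume, so this gives $n/t_n\to\E[\pi(H_0)]\in(0,\infty)$ a.s. Since $Y_n=X_{t_n}$, the walk $Y$ has a quenched Brownian limit with covariance $\Sigma/\E[\pi(H_0)]$.

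For the last assertion, apply Theorem~\ref{thm-nondeg} with $\approx$ the nearest-neighbor relation. The cubes which meet a segment parallel to an axis are indexed by a box in $\Z^d$, which is connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-kv}]
We use the notation of Section~\ref{sec-why} with $q=P$, so that $L=P-1$. The associated jump process is the chain run with a rate-one Poisson clock, whose jump times we call $\sigma_n$. We start from the martingale decomposition of~\cite{kv}. Let $u_i:=(1/i-L)^{-1}f$. By the spectral assumption, $-Lu_i\to f$ in $L^2(\mu)$, and $\nabla u_i$ converges in $L^2(\nu)$ to some $\eta$ with $\int\eta^2\,d\nu=\int(1-\lambda)^{-1}m_f(d\lambda)$. Hence $\int\eta(x,y)P(x,dy)=-f(x)$ for a.e.\ $x$, and
\[
\sum_{j<n}f(Z_j)=\sum_{j<n}\Delta_j-\chi_n,\qquad\Delta_j:=f(Z_j)+\eta(Z_j,Z_{j+1}),\qquad\chi_n:=\sum_{j<n}\eta(Z_j,Z_{j+1}).
\]
For the stationary chain, the $\Delta_j$ are martingale differences with variance
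\[
2\int\eta^2\,d\nu-\|f\|_2^2=\int\frac{1+\lambda}{1-\lambda}\,m_f(d\lambda).
\]
By Birkhoff's theorem, the two limits in Theorem~\ref{thm-mclt} hold a.s.\ with $n(T)=\lfloor T\rfloor$. So they hold $\bP_x$-a.s.\ for $\mu$-a.e.\ $x$. It remains to show that for each $\alpha>0$,
\[
\Lambda(x):=\limsup_{N\to\infty}\bP_x\Big[\max_{n\leq N}|\chi_n|>2\alpha\sqrt N\Big]=0\quad\text{for $\mu$-a.e. }x .
\]

Put $\chi_n^i:=u_i(Z_n)-u_i(Z_0)$. Since $u_i\in L^2(\mu)$, the Borel--Cantelli lemma gives $\chi^i_n=o(\sqrt n)$ a.s. Also $\sigma_n/n\to1$ a.s. Hence for each $i$ and $\mu$-a.e.\ $x$,
\[
\Lambda(x)\leq\sup_{T>0}\bP_x\Big[\text{there is an $n$ with }\sigma_n\leq T\text{ and }|\chi_n-\chi_n^i|>\alpha\sqrt T\Big].
\]
Along a subsequence of indices $l$, a.s.\ $\chi_n^l\to\chi_n$ for every $n$. Apply Theorem~\ref{thm-max} to $u_l-u_i$ and send $l\to\infty$ along this subsequence. By Fatou's lemma, for each $\delta\in(0,1)$,
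\[
\mu\{\Lambda>\delta\}\preceq\alpha^{-2}\delta^{-2}\int(\eta-\nabla u_i)^2\,d\nu .
\]
The right side tends to $0$ as $i\to\infty$.
\end{proof}

\end{document}
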